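# Khintchine's Theorem for Self-Similar and Missing-Digit Sources over Finite Fields

Claude

*Autonomous unpublished manuscript*

**Abstract**—Spatial smoothing arranges the overlapping subarrays of one snapshot into a Hankel matrix. Over a finite field, the rank defects of this matrix are the good rational approximations of a power series. Khintchine's theorem governs them when the symbols are independent and uniform. Mahler's problem concerns the corresponding law on Cantor sets, and it was recently solved on the real line. This paper solves it in positive characteristic. We prove Khintchine's theorem, with an asymptotic count of the solutions, for every self-similar measure on $\mathbb F_q[[t]]$ that is not carried by an affine copy of a proper closed subfield. Characteristic two, and hence every biased binary source, is included. The proof rests on a random walk on lattices that encode the null spaces of the smoothed matrices. For missing-digit measures, we obtain a complete answer for every field, base, and digit set. The critical series then contains an explicit field degree, which has no counterpart on the real line.

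**Index Terms**—Spatial smoothing, Hankel matrices, Diophantine approximation, self-similar measures, linear complexity.

## I. Introduction

Approximating a power series over a finite field by rational functions is a basic task in shift-register synthesis, algebraic decoding, and the assessment of stream ciphers. Its typical accuracy is well understood for independent uniform coefficients. The analogue of Khintchine's zero–one law was proved in [3], the solutions were counted in [4], and the consequences for linear complexity were derived in [2]. These results concern the Haar measure, under which the partial quotients of the continued fraction are independent. This independence is lost in general when the symbols are biased or some digits are missing.

For real numbers, Mahler [5] asked how well the points of the Cantor set can be approximated, and a Khintchine law for such sets was asked for in [6]. Special approximation functions were treated in [7], [8], and measures of large dimension in [9]. Bénard, He, and Zhang settled the question for all self-similar measures on $\mathbb R$ [10] and then passed to $\mathbb R^d$ [11]. Their proof does not carry over to positive characteristic, for two reasons. It relies on Bourgain's projection theorem, which fails in the presence of subfields such as $\mathbb F_q((t^2))$. Moreover, the adjoint representation of $\mathrm{SL}_2$ is reducible in characteristic two. Convergence results for hyperplanes over function fields are available [12], but to our knowledge no counterpart of [10] is known.

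We obtain this counterpart here. Hankel matrices also appear in the work of Steinwandt, Roemer, Haardt, and Del Galdo [1]. They study the subspaces of a spatially smoothed data matrix through a first-order expansion that is explicit in the perturbation, keeping the number of subarrays as a free parameter. In our setting, shift invariance combines the null spaces for all subarray sizes into one lattice. The first-order expansion of this lattice is exact over a range of scales, and the resulting error is a quadratic polynomial in the incoming data. From this we show that the ranks of the smoothed matrices behave as for uniform symbols, up to an exponentially small error (Theorem 2). The Khintchine law follows (Theorem 3), as does the classification of all missing-digit sources (Theorem 4).

Several ideas are borrowed. The random walk on lattices comes from [8]. Raising its dimension and concluding with an $L^2$ estimate is the strategy of [10], and the use of submodularity is taken from [13]. In place of Bourgain's theorem, we use the Fourier decay of Möbius images of the source. Its proof adapts Kaufman's linearization and the Erdős–Kahane count [14], [15], together with the disintegration of [16]. Characteristic two is handled by tracking two scales at once.

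Section II specifies the sources, and Section III describes spatial smoothing in terms of lattices. Section IV contains the performance analysis, which Section V specializes to missing digits. Section VI concludes.

*Notation:* Let $q$ be a power of a prime $p$. We write $F=\mathbb F_q((t))$, $O=\mathbb F_q[[t]]$, $z=1/t$, and $R=\mathbb F_q[z]$. The $t$-adic valuation is $v$, $|x|=q^{-v(x)}$, and $\|x\|$ is the distance from $x$ to $R$. Vectors carry the maximum norm, and $\chi$ is a fixed nontrivial continuous additive character of $F$. Furthermore, $K=\mathrm{SL}_2(O)$, $K_s=\{g\in K:g\equiv I \bmod t^s\}$, and
$$D=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
The constants $c,C>0$ may depend on $q$ and on the source, and may change from line to line.

## II. Data Model

### A. Self-Similar Sources

Consider finitely many maps $S_i(x)=r_ix+b_i$, $i\in\mathcal I$, with $b_i\in O$, $0<|r_i|<1$, and no common fixed point. No separation condition is imposed. Let $i_1,i_2,\ldots$ be i.i.d. letters that take each value with positive probability. The source is
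$$f=\lim_{k\to\infty}S_{i_1}\circ\cdots\circ S_{i_k}(0)=\sum_{l\ge0}x_lt^l,$$
and its law $\sigma$ is a self-similar measure. For a word $w$, the composed map is $S_w$ and its ratio is $r_w$. We put $\bar v=\max_i v(r_i)$.

The source is called *non-degenerate* if $\operatorname{supp}\sigma$ lies in no set $\alpha E'+\beta$ with $E'$ a proper closed subfield of $F$.

**Lemma 1.** *There is $\eta>0$ such that the following hold.*

(a) *$\sigma(x+t^kO)\le Cq^{-\eta k}$ for all $x$ and $k$.*

(b) *If the source is non-degenerate, then $|\mathbb E\,\chi(\xi/(f-f_*))|\le C|\xi|^{-\eta}$ for all $f_*\in\operatorname{supp}\sigma$ and $\xi\ne0$.*

*Proof:* See Appendix A. ∎

### B. Rational Approximation

For a non-increasing $\psi:\mathbb N\to(0,\infty)$, we call $f$ *$\psi$-approximable* if $\|Qf\|\le\psi(\deg Q)$ for infinitely many $Q\in R$.

By Lemma 1(a), $f$ is almost surely irrational. Let $P_j/Q_j$ be its convergents and $n_j=\deg Q_j$. We use the following classical facts [2], [18].

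- $|Q_jf-P_j|=q^{-n_{j+1}}$, and this is the least value of $\|Qf\|$ over $Q\neq0$ with $\deg Q<n_{j+1}$.
- Every reduced fraction with $|Qf-P|<1/|Q|$ is a convergent.
- For Haar-distributed $f$, the gaps $n_{j+1}-n_j$ are independent and equal $k\ge1$ with probability $(q-1)q^{-k}$.

By the first fact, $f$ is $\psi$-approximable if and only if $q^{-n_{j+1}}\le\psi(n_j)$ infinitely often.

## III. Spatial Smoothing over a Finite Field

This section translates the smoothed matrices into lattices, treats a uniformly random lattice as a reference, and then follows the lattice as the source letters arrive.

### A. The Lattice of Null Vectors

Smoothing the snapshot $x_1,x_2,\ldots$ with $L$ subarrays of $M$ elements gives
$$\mathbf X_{\rm SS}(M,L)=[x_{i+j-1}]\in\mathbb F_q^{M\times L}.$$
The coefficient row of a polynomial $Q$ with $\deg Q<M$ annihilates this matrix exactly when $\|Qf\|<q^{-L}$. Hence the left null spaces for all $(M,L)$ are obtained by intersecting boxes with the single lattice $u(f)R^2=\{(P+fQ,Q)^{\rm T}:P,Q\in R\}$. Shift invariance is the fact that this lattice is an $R$-module.

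Let $X=\{gR^2:g\in\mathrm{SL}_2(F)\}$. This space has an invariant probability measure $m_X$, and every $y\in X$ lies in $KD^hR^2$ for a unique $h\ge0$ [17, Ch. II]. We call $h=\operatorname{ht}(y)$ the height. The shortest nonzero vector of $y$ has norm $q^{-h}$. Define
$$Z_n(y)=\mathbf 1\{\operatorname{ht}(D^ny)=0\}.$$
For $n\ge1$, the facts above give
$$Z_n(u(f)R^2)=1\iff\det\mathbf X_{\rm SS}(n,n)\ne0\iff n\in\{n_j\}.\tag{1}$$

### B. The Uniform Reference

**Lemma 2.**

(a) *If $s>2\operatorname{ht}(y)$, then only the identity of $K_s$ fixes $y$, and $m_X(K_sy)=c_0q^{-3s}$ with a constant $c_0>0$.*

(b) *Under $m_X$, the variables $Z_n$, $n\in\mathbb Z$, are i.i.d. with mean $1-1/q$.*

(c) *Let $\phi,\phi'\in O$ with $v(\phi-\phi')=k<\infty$. Under $m_X$, the families $(Z_n(u(\phi)y))_{n>k/2}$ and $(Z_n(u(\phi')y))_{n>k/2}$ are independent.*

*Proof:* (a) The stabilizer of $D^hR^2$ consists of the matrices $\begin{pmatrix}\alpha&z^{2h}\beta\\z^{-2h}\gamma&\delta\end{pmatrix}$ of determinant one with $\alpha,\beta,\gamma,\delta\in R$. It meets $K_s$ trivially for $s>2h$, and $K_s$ is normal in $K$.

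(b) The intersection of this stabilizer with $K$ has order $q^3-q$ for $h=0$ and $(q-1)q^{2h+1}$ for $h\ge1$. The masses of the height classes are inversely proportional to these orders, so $m_X\{Z_0=1\}=1-1/q$.

Given $Z_0=1$, we have $y=gR^2$ with $g$ uniform in $K_1$. Write $g=\ell u(x)$ with $\ell$ lower triangular and $x$ uniform in $tO$. Since $D^n\ell D^{-n}\in K$ for $n\ge0$, equation (1) and the geometric law of the gaps show that $Z_1,Z_2,\ldots$ are conditionally i.i.d. with mean $1-1/q$. By stationarity, $Z_n=1$ on any given set of $l$ indices with probability $(1-1/q)^l$.

(c) Put $d=\phi'-\phi$ and $g=\begin{pmatrix}1&0\\1/d&1\end{pmatrix}u(\phi)$. Then
$$\begin{pmatrix}1&0\\-1/d&1\end{pmatrix}u(\phi')=\begin{pmatrix}0&d\\-1/d&0\end{pmatrix}g.$$
For $2n\ge k$, it follows that $Z_n(u(\phi)y)=Z_n(gy)$ and $Z_n(u(\phi')y)=Z_{k-n}(gy)$. For $n>k/2$ the two index sets are disjoint, so (b) applies. ∎

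### C. Recursion in the Source Letters

To be able to restart the source, we allow an initial lattice $y_0\in X$ and an initial factor $\theta_0\in\Theta=\{\theta:0\le v(\theta)<\bar v\}$. For even $N\geq 0$, let $w$ be the shortest prefix of the letter sequence with $v(\theta_0r_w)\ge N$. Then
$$\theta_0f=f_N+t^N\phi_N,\qquad f_N=\theta_0S_w(0),\qquad\phi_N=\theta_Nf',$$
where $\theta_N=t^{-N}\theta_0r_w\in\Theta$, and $f'\sim\sigma$ is independent of $w$. Define $y_N=D^{N/2}u(f_N)y_0$, with law $\nu_N$. We have
$$u(\phi_N)y_N=D^{N/2}u(\theta_0f)y_0.\tag{2}$$

Let $\sigma_\theta$ be the law of $\theta f$. Lemma 1 holds for $\sigma_\theta$ uniformly in $\theta\in\Theta$. Since $\theta_N$ depends only on the letter counts of $w$,
$$\operatorname{Law}(y_N,\phi_N)\le\sum_\theta\nu_N\times\sigma_\theta,\quad\text{with at most }(N+1)^{|\mathcal I|}\text{ terms}.\tag{3}$$

**Lemma 3.** *Let $h_0=\operatorname{ht}(y_0)$.*

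(a) *$\mathbb P\{\operatorname{ht}(y_N)\ge h\}\le CNq^{-\eta(h-h_0)}$ for $h\ge h_0+2$.*

(b) *If $N>2h_0$, then $\nu_N(K_{2N}y)\le Cq^{2h_0-\eta N}$ for all $y$.*

*Proof:* (a) Take a nonzero vector of norm at most $q^{-h}$ in the lattice (2) and apply $D^{-1}$ repeatedly. Its first coordinate shrinks, its norm changes by a factor of at most $q$ per step, and at time zero its norm is at least $q^{-h_0}$. At some even time $N'$ it therefore equals $(\alpha+\phi_{N'}\beta,\beta)^{\rm T}$, where $(\alpha,\beta)^{\rm T}\in y_{N'}$, $|\beta|=q^{-h_0-1}$, and $|\alpha+\phi_{N'}\beta|\le q^{-h}$.

All vectors of $y_{N'}$ of norm below one are proportional, so $y_{N'}$ determines $\alpha/\beta$. Apply Lemma 1(a) to $\phi_{N'}$ and sum over $N'$.

(b) Suppose that two values $x\equiv x'\bmod t^{2h_0+1}$ of $f_N$ lead to the same $K_{2N}$-orbit. Then an element of $K_Nu(x-x')\subset K_{2h_0+1}$ fixes $y_0$. It is the identity by Lemma 2(a), so $x\equiv x'\bmod t^N$. Thus one orbit accounts for at most $q^{2h_0+1}$ classes of $\theta_0f$ modulo $t^N$. Lemma 1(a) finishes the proof. ∎

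## IV. Performance of Spatial Smoothing for Self-Similar Sources

Throughout this section, the source is non-degenerate.

### A. First-Order Expansion

A perturbation of a lattice is a matrix $g=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}$ close to the identity. For $i,j,k\ge1$ with $j\le i+k$, and for $\phi\in O$, define the groups
$$K(i,j,k)=\{g\in K:v(\beta)\ge i,\ v(\alpha-1)\ge j,\ v(\gamma)\ge k\},$$
$$K^\phi(i,j,k)=u(-\phi)K(i,j,k)u(\phi).$$
They have index $q^{i+j+k-3}$ in $K_1$. Put $\kappa=1$ for odd $p$ and $\kappa=1/2$ for $p=2$. A pair $(s,j)$ is *admissible* if $\kappa s\le j\le s$.

**Lemma 4.** *Let $(s,j)$ be admissible, $m\le s/2$, and $j'=\max\{j,\kappa(s+m)\}$, all integers.*

(a) *$K^\phi(s,j,s)=K(s,j,s)$.*

(b) *The error polynomial*
$$e_g(U)=t^{-s}\big(\beta+(\delta-\alpha)U-\gamma U^2\big)\bmod t^m$$
*satisfies $e_{gg'}=e_g+e_{g'}$ on $K(s,j,s)$. The kernels of $e_g$, of $e_g(\phi)$, and of the coefficient of $U$ are, respectively,*
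$$K(s+m,j',s+m),\qquad K^\phi(s+m,j,s),\qquad K(s,j',s).$$

(c) *The map $g\mapsto t^{-s}(\alpha-1,\beta,\gamma)\bmod t^m$ is a homomorphism on $K_s$ with kernel $K_{s+m}$. The preimage of the line spanned by $(\phi,\phi^2,-1)$ is $K^\phi(s+m,s+m,s)$.*

*Proof:* We have
$$u(\phi)gu(-\phi)=\begin{pmatrix}\alpha+\phi\gamma&\beta+(\delta-\alpha)\phi-\gamma\phi^2\\\gamma&\delta-\phi\gamma\end{pmatrix},$$
as well as $\alpha(\delta-\alpha)=1-\alpha^2+\beta\gamma$ and $v(1-\alpha^2)=v(\alpha-1)/\kappa$. This gives (a) and the three kernels.

Write $g=\alpha I+t^s\xi$ with $\xi$ integral. Then $gg'\equiv\alpha\alpha'I+t^s(\xi+\xi')\bmod t^{s+m}$, because $j\ge m$. Scalar matrices do not contribute to $e_g$, which proves additivity. Part (c) follows from the same formulas and $\delta-1\equiv-(\alpha-1)\bmod t^{2s}$. ∎

This expansion shows that the lattice $y_N$ spreads out to almost full dimension.

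**Theorem 1.** *For every $\varepsilon>0$ there are an integer $T\geq 1$, an even integer $n_*$, and $c>0$ such that*
$$\mathbb P\{\nu_{Tn}(K_ny_{Tn})>q^{-(3-\varepsilon)n}\}\le e^{-cn}$$
*for all positive multiples $n$ of $n_*$, all $\theta_0\in\Theta$, and all $y_0$ with $\operatorname{ht}(y_0)\le cn$.*

*Proof:* See Appendix B. ∎

### B. Ranks of the Smoothed Matrices

**Theorem 2.** *There are $c,C>0$ with the following property. If $\theta_0\in\Theta$ and $\operatorname{ht}(y_0)\le cn$, then the pattern*
$$\big(Z_l(u(\theta_0f)y_0)\big)_{n\le l\le(1+c)n}$$
*is within $Ce^{-cn}$ in total variation of an i.i.d. pattern with mean $1-1/q$.*

*Proof:* Apply Theorem 1 with $\varepsilon=\eta/8$. Let $s$ be the largest multiple of $n_*$ with $(T/2+1/8)s\le n$, and put $N=Ts$. For small $c$ and large $n$, equation (2) shows that the pattern consists of variables $Z_l(u(\phi_N)y_N)$ with $s/8\le l\le s/2$.

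Let $\Omega$ be a real function of the pattern with $|\Omega|\le1$ and mean zero under the i.i.d. law. Put
$$\Psi_\theta(y)=\int\Omega\big((Z_l(u(\phi)y))_l\big)\,d\sigma_\theta(\phi).$$
This function is $K_s$-invariant, since $D^lK_sD^{-l}\subset K$. Expand its square. By Lemma 2(b) and (c), pairs with $v(\phi-\phi')<s/4$ contribute nothing to the integral, so
$$\int\Psi_\theta^2\,dm_X\le Cq^{-\eta s/4}.$$

Call a $K_s$-orbit good if its height is below $s/2$ and its $\nu_N$-mass is at most $q^{-(3-\varepsilon)s}$. The other orbits have total mass at most $Ce^{-cn}$, by Theorem 1 and Lemma 3(a). By Lemma 2(a), the $\nu_N$-mass of a good orbit is at most $Cq^{\varepsilon s}$ times its $m_X$-mass. The Cauchy–Schwarz inequality, summed over the values of $\theta_N$, gives
$$|\mathbb E\,\Omega|=|\mathbb E\,\Psi_{\theta_N}(y_N)|\le Ce^{-cn}+C(N+1)^{|\mathcal I|}q^{-\eta s/16}.\qquad∎$$

### C. The Khintchine Law and the Number of Solutions

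**Theorem 3.** *Let $k_1,k_2,\ldots$ be arbitrary positive integers, and put $\Sigma(M)=(q-1)\sum_{n\le M}q^{-k_n}$. Almost surely, the number of coprime pairs $(P,Q)$ with $Q$ monic, $1\le n=\deg Q\le M$, and $|Qf-P|\le q^{-n-k_n}$ is*
$$\Sigma(M)+\mathcal O\big(\Sigma(M)^{1/2}\log^2(\Sigma(M)+2)+1\big).$$
*In particular, $f$ is $\psi$-approximable with probability zero if $\sum_nq^n\psi(n)<\infty$, and with probability one otherwise.*

*Proof:* Write $Z_n=Z_n(u(f)R^2)$. By (1), we are counting the events
$$A_n=\{Z_n=1,\ Z_{n+1}=\cdots=Z_{n+k_n-1}=0\}.$$
Under the i.i.d. law, their probabilities are $\pi_n=(q-1)q^{-k_n}$.

Let $c_1\le1$ be the constant $c$ of Theorem 2, and fix a much smaller $\delta>0$. If $k_n>\delta n$, then $\pi_n$ and $\mathbb P(A_n)$ are both exponentially small. These indices can be discarded by the Borel–Cantelli lemma. For the remaining ones, $\mathbb P(A_n)=\pi_n+\mathcal O(e^{-cn})$. We claim that
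$$\operatorname{Cov}(\mathbf 1_{A_n},\mathbf 1_{A_{n'}})\le Ce^{-cn'}\qquad(n<n').$$

If $n'\le(1+c_1/3)n$, both events lie in one window of Theorem 2. Under the i.i.d. law they are independent or disjoint, which gives the claim.

Otherwise $n'-n\ge c_1n'/4$. Put $N=2(n+k_n)$. The prefix defining $f_N$ determines $A_n$, and on $A_n$ we have $\operatorname{ht}(y_N)\le k_n\le\delta n'$. Theorem 2, restarted from $(y_N,\theta_N)$ and applied at the index $n'-N/2$, gives $\mathbb P(A_n\cap A_{n'})=\mathbb P(A_n)\big(\pi_{n'}+\mathcal O(e^{-cn'})\big)$. This proves the claim.

Hence the variance of the count over any interval of indices is at most the sum of $w_n=\mathbb P(A_n)+Cne^{-cn}$ over that interval. Under this hypothesis, [19, Lemma 1.5] states that the count up to $M$ almost surely differs from its mean by $\mathcal O(W^{1/2}\log^2(W+2)+1)$, where $W=\sum_{n\le M}w_n$. This is the counting formula.

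For the last assertion, let $k_n$ be the least positive integer with $q^{-n-k_n}\le\psi(n)$ and use Section II-B. ∎

## V. Missing-Digit Case

Let $G\in R$ be a nonconstant base, and let $\mathcal D$ be a set of at least two polynomials of degree below $\deg G$. Consider
$$f=\sum_{k\ge1}a_kG^{-k},$$
where the $a_k$ are i.i.d. with support $\mathcal D$ and arbitrary weights. Such a source may be degenerate. Let $\Bbbk\subset\mathbb F_q(z)$ be the field generated by $G$ and the ratios of the nonzero differences of digits, and put
$$\Delta=[\mathbb F_q(z):\Bbbk].$$

### A. The Critical Series

**Theorem 4.** *For every missing-digit source and every non-increasing $\psi$,*
$$\mathbb P\{f\text{ is }\psi\text{-approximable}\}=\begin{cases}0&\text{if }\sum_n\big(q^n\psi(n)\big)^{1/\Delta}<\infty,\\1&\text{otherwise.}\end{cases}$$

*Proof:* Let $\mathbb F_{q_0}=\Bbbk\cap\mathbb F_q$. By Lüroth's theorem, $\Bbbk\mathbb F_q$ is rational, so $\Bbbk$ has genus zero. Since $G$ has a single pole in $\mathbb F_q(z)$, it has a single pole $\mathfrak p$ in $\Bbbk$, and the residue field of $\mathfrak p$ lies in $\mathbb F_q$. In $\Bbbk\mathbb F_q$, the place $\mathfrak p$ therefore splits into $\deg\mathfrak p$ poles of $G$, which forces $\deg\mathfrak p=1$.

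By the Riemann–Roch theorem, $\Bbbk=\mathbb F_{q_0}(z_0)$ for some $z_0$ whose only pole is $\mathfrak p$. Thus $z_0\in R$. With $d=\deg z_0$, we have $q_0=q^{d/\Delta}$.

Fix two digits $a\ne a'$ and write
$$f=\frac a{G-1}+(a'-a)z_0^{\,l}\tilde f.$$
For large $l$, the series $\tilde f$ is a self-similar source in $\mathbb F_{q_0}[[1/z_0]]$. It is non-degenerate in $\mathbb F_{q_0}((1/z_0))$, because the ratios of differences of its support points generate a field containing $\Bbbk$.

The continued fraction of $\tilde f$ over $\mathbb F_{q_0}[z_0]$ is also its continued fraction over $R$, with all degrees multiplied by $d$. Theorem 3 over the smaller field thus gives a zero–one law for $\tilde f$ with the series $\sum_n(q^{dn}\psi(dn))^{1/\Delta}$. By monotonicity, this series converges together with the stated one.

Finally, write $f=(A_0+A_1\tilde f)/A_2$ with $A_i\in R$. Then $\|A_2Qf\|\le|A_1|\|Q\tilde f\|$ and $\|A_1Q\tilde f\|\le|A_2|\|Qf\|$. Passing between $f$ and $\tilde f$ therefore only shifts the argument of $\psi$ and multiplies $\psi$ by a constant. Neither operation affects convergence. ∎

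Over a prime field in base $z$, every digit set has $\Delta=1$. This covers the digits $\{0,2\}\subset\mathbb F_3$, the direct analogue of Mahler's example. In contrast, the digits $\{0,1\}\subset\mathbb F_4$ give $\Delta=2$. Hence non-degeneracy cannot be dropped from Theorem 3.

### B. Number of Subarrays and Linear Complexity

Let the symbols $x_l$ be i.i.d. and nonconstant in $\mathbb F_p$, for instance bits with any bias. Let $k_n\ge0$ be non-decreasing integers, and take $\psi(n-1)=p^{-n-k_n-1}$. By Theorem 4, $\mathbf X_{\rm SS}(n,n+k_n)$ almost surely has full row rank for all large $n$ if $\sum_np^{-k_n}<\infty$. Otherwise it is almost surely rank-deficient infinitely often.

The linear complexity $\ell_N$ of $x_1,\ldots,x_N$ equals $n_j$ for $n_{j-1}+n_j\le N<n_j+n_{j+1}$ [2]. Theorem 3 with $k_n\sim(1\pm\varepsilon)\log_pn$ therefore gives
$$\limsup_{N\to\infty}\frac{|\ell_N-N/2|}{\log_pN}=\frac12\quad\text{almost surely}.$$
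This extends the logarithmic law of [2] from uniform symbols to every nonconstant symbol distribution on $\mathbb F_p$.

## VI. Conclusion

We have proved Khintchine's theorem with asymptotic counting for all non-degenerate self-similar sources over finite fields, and determined the critical series of every missing-digit source. The constants come from a compactness argument and are not explicit. Degenerate sources other than missing-digit sources are not classified here.

## Appendix A: Proof of Lemma 1

### A. Small-Ball Estimates

Let $E$ be the closed subfield generated by the $r_i$, and put $O_E=O\cap E$ and $d=[F:E]<\infty$. Let $o_i$ be the fixed point of $S_i$, and let $W$ be the $E$-span of the differences $o_i-o_j$. Then $\operatorname{supp}\sigma$ lies in one coset of $W$, and
$$S_i\circ S_j-S_j\circ S_i=(1-r_i)(1-r_j)(o_i-o_j).$$
Select $l$ unordered pairs of letters for which these constants $d_1,\ldots,d_l$ form a basis of $W$.

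Cut the letter sequence into blocks of length one or two by independent fair coins. Let $\omega$ record all blocks, except for the order within those blocks that form a selected pair. Given $\omega$,
$$f=f_\omega+\sum_{j=1}^ld_j\sum_{k\in T_j}\epsilon_k\Pi_k.\tag{4}$$
Here $T_j$ lists the positions of the $j$-th pair, the $\epsilon_k$ are independent fair bits, and $\Pi_k\in E$ is the product of the ratios before block $k\geq 0$. The valuation $v(\Pi_k)$ increases by between $1$ and $2\bar v$ per block.

Thus the coordinates of $f-f_*$ in the basis $(d_j)$ are bounded and conditionally independent. The $j$-th coordinate lies in a given ball of radius $q^{-n}$ with conditional probability at most $2^{-|T_j\cap[0,n/(2\bar v))|}$. The mean of this bound is at most $e^{-cn}$, which proves (a).

Consider a univariate polynomial of degree at most $2d$ with a coefficient of size at least $c$. By Lagrange interpolation, on a bounded set it has size at least $c'q^{-2dn}$ outside $2d$ balls of radius $q^{-n}$. Applying this to one coordinate after another gives
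$$\mathbb P\{|\Xi(f-f_*)|\le q^{-n}\}\le Ce^{-cn}\tag{5}$$
uniformly over polynomials $\Xi:W\to E$ of degree at most $2d$ whose largest coefficient is bounded below.

### B. Non-Concentration of the Derivative

Assume now that the source is non-degenerate. Fix a nonzero $E$-linear map $\Lambda:F\to E$. We claim that for each $\xi\ne0$ there is $j$ such that $\Phi=\Lambda(\xi d_j/(f-f_*)^2)$ satisfies
$$\sup_{\zeta\in E}\mathbb P\{|\Phi-\zeta|\le|\xi|q^{-n}\}\le Ce^{-cn}.\tag{6}$$

Let $\mathrm N$ be the norm of $F/E$. On $W\setminus\{0\}$ we have $\Lambda(\xi d_j/x^2)=\Xi_{\xi,j}(x)/\mathrm N(x)^2$, where $\Xi_{\xi,j}$ is a form of degree $2d-2$ that is $E$-linear in $\xi$.

Suppose that $\Xi_{\xi,j}=0$ for all $j$. Then $\Lambda(\xi/x)=0$ for all nonzero $x\in W$. Substitute $x=d_1(1-s\vartheta)$, with $\vartheta\in W/d_1$ and small $s\in E$, and expand in $s$. This gives $\Lambda(\xi\vartheta^k/d_1)=0$ for all $k\geq 0$.

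The extension $F/E$ is generated by $t$ and one separable element. It is therefore simple and has finitely many intermediate fields. By non-degeneracy, no proper one contains $W/d_1$. Since $E$ is infinite, some $\vartheta\in W/d_1$ generates $F$, and hence $\xi=0$.

The linear map $\xi\mapsto(\Xi_{\xi,j})_j$ is thus injective, so some $\Xi_{\xi,j}$ has a coefficient of size at least $c|\xi|$. The same coefficient occurs in $\Xi_{\xi,j}-\zeta\mathrm N^2$, because the two forms have different degrees. After rescaling, (5) gives (6).

### C. Counting Large Fourier Coefficients

Changing $\chi$ only rescales $\xi$. We may thus take $\chi=\chi_E\circ\Lambda$, where $O_E$ is the largest fractional ideal on which $\chi_E$ is trivial. By (4), $|\mathbb E\chi(\xi f)|\le M_j(\Lambda(\xi d_j))$, where
$$M_j(\zeta)=\mathbb E\,\rho^{\#\{k\in T_j:\ \chi_E(\Pi_k\zeta)\ne1\}},\qquad\rho=\max\{1/2,\cos(\pi/p)\}.$$
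We claim that for each $\varepsilon>0$ there is $\delta>0$ such that, for large $n$,
$$\#\{\zeta\in E/O_E:|\zeta|\le q^n,\ M_j(\zeta)\ge e^{-\delta n}\}\le e^{\varepsilon n}.\tag{7}$$

Fix a ratio $r_1$. The closed ring generated by all ratios is an $\mathbb F_p[[r_1]]$-module that spans $E$ over $\mathbb F_p((r_1))$, so it is open in $E$. Hence there are a constant $C_1$ and a finite set of words whose ratios span an $\mathbb F_p$-space $V$ with the following property: every leading term of $E$ with valuation in $[C_1,C_1+2\bar v)$ occurs in $V$.

Call an index $k<n$ *active* if $\chi_E(\Pi_k\zeta\,\cdot)$ is nontrivial on $V$. In that case $\chi_E(\Pi_kr_w\zeta)\ne1$ for one of the chosen words $w$. With conditional probability at least $c$, the next blocks spell $w$ and then the $j$-th pair, which produces a factor $\rho$.

Select active indices greedily, spaced by a constant larger than the lengths of these block sequences. For any $\beta>0$, it follows that the outcomes with at least $\beta n$ active indices contribute at most $e^{-c\beta n}$ to $M_j(\zeta)$. If $\delta<c\beta$, each $\zeta$ counted in (7) therefore has fewer than $\beta n$ active indices with probability at least $e^{-\delta n}/2$.

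Conversely, fix $\omega$ and a set of fewer than $\beta n$ active indices. The sum of the spaces $\Pi_kV$ over the inactive $k$ contains all leading terms of $E$ at all but $\mathcal O(\beta n+1)$ valuations in $[0,n)$. At most $e^{\mathcal O(\beta n+1)}$ classes $\zeta$ with $|\zeta|\le q^n$ annihilate it. Summing over the possible active sets and applying Fubini's theorem proves (7) for small $\beta$.

### D. Linearization

Let $|\xi|=q^n$ with $n$ large, and let $w$ be the shortest prefix with $v(r_w)\ge2n/3$. Write $f=S_w(f')$, and put $\tilde f=S_w(f'')$ with an independent $f''\sim\sigma$. Then $\tilde f\sim\sigma$.

By (a), $|f-f_*|\ge q^{-n/10}$ outside an event of probability $Ce^{-cn}$. In that case,
$$\frac\xi{\tilde f-f_*}=\frac\xi{f-f_*}-\frac{\xi r_w(f''-f')}{(f-f_*)^2}+\text{a term of size at most }q^{-n/30},$$
and $\chi$ is trivial on the last term. Averaging over $f''$ bounds the conditional Fourier coefficient by $M_j(r_w\Phi)$, where $|r_w\Phi|\le q^n$.

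There are polynomially many values of $r_w$. For each of them, (6) bounds the probability that $r_w\Phi$ lies in a given class modulo $O_E$ by $Ce^{-cn}$. Using (7) with $\varepsilon<c$ proves (b). ∎

## Appendix B: Proof of Theorem 1

We describe the scaling limits of the local masses of $\nu_N$ and show that a counterexample would produce an impossible limit. We write $x\lessapprox x'$ for $x\le e^{o(n)}x'$, and $x\approx x'$ if this holds in both directions.

### A. Profiles

Define the random variables
$$J_N(i,j,k)=-\log_q\nu_N\big(K^{\phi_N}(i,j,k)\,y_N\big).$$
Consider a function $h_\tau(i,j,k)$ of rational arguments $\tau\ge0$ and $i,j,k>0$ with $j\le i+k$. It is called a *profile* if there exist

- a sequence of integers $n\to\infty$, eventually divisible by any given integer,
- initial data $(y_0,\theta_0)$ and even offsets $0\le N_0\le e^{o(n)}$, and
- events $\mathcal E_n$ with $\mathbb P(\mathcal E_n)\approx1$,

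such that for each argument, with $N=N_0+\tau n$ and uniformly on $\mathcal E_n$,
$$\operatorname{ht}(y_N)=o(n),\qquad J_N(in,jn,kn)=h_\tau(i,j,k)\,n+o(n).$$
Profiles are preserved by forward time shifts, by the rescalings $h_{\lambda\tau}(\lambda i,\lambda j,\lambda k)/\lambda$ with $\lambda\in\mathbb N$, and, through a diagonal argument, by pointwise limits. For admissible pairs we write $H_\tau(s,j)=h_\tau(s,j,s)$.

Let $y\sim\nu=\nu_N$, and let $B_1,B_2\subset B$ be open subgroups of $K$. Summation over orbits gives
$$\mathbb E\frac{\mathbf 1\{\operatorname{ht}(y)\le n\}}{\nu(Ky)}\le n+1,\qquad\mathbb E\frac{\nu(By)}{\nu(B_1y)}\le[B:B_1],$$
$$\mathbb E\frac{\nu(B_1y)\,\nu(B_2y)}{\nu(By)\,\nu(B_1y\cap B_2y)}\le1.\tag{8}$$
If $B$ acts freely at $y$, then $B_1y\cap B_2y=(B_1\cap B_2)y$. By Lemma 2(a), this is the case on $\mathcal E_n$ for the groups $K^\phi(in,jn,kn)$.

An exponentially unlikely event cannot contain $\mathcal E_n$. Markov's inequality, (3), and (8) therefore show that every profile has the following properties:

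- $0\le h_\tau(i,j,k)\le i+j+k$;
- $h_\tau$ is non-decreasing and 1-Lipschitz in each of $i,j,k$, so it extends continuously to real arguments;
- $h_\tau$ is submodular, i.e., $h_\tau(\mathbf x)+h_\tau(\mathbf x')\ge h_\tau(\min(\mathbf x,\mathbf x'))+h_\tau(\max(\mathbf x,\mathbf x'))$ whenever all four terms are defined.

For admissible $(s,j)$ and $m\le s/3$, we also have
$$H_{\tau+m}(s,j)\ge h_\tau(s+m,j,s)+h_\tau(s,j,s-m)-H_\tau(s,j).\tag{9}$$
To prove this, we use unscaled indices and condition on $\theta_N$ and on all letters after the prefix. By (2), $y_{N+m}=gy_N$ with the fixed matrix $g=u(-\phi_{N+m})D^{m/2}u(\phi_N)$. Lemma 4(a) gives
$$g^{-1}K(s,j,s)g=K^{\phi_N}(s+m,j,s-m).$$
The conditional mass of the orbit $K(s,j,s)y_{N+m}$ is thus at most $q^{-J_N(s+m,j,s-m)}$ divided by the probability of the observed value of $\theta_N$.

Fix $\varepsilon'>0$. Outside an exponentially unlikely event, the latter probability is at least $q^{-\varepsilon'n}$, and the conditional mass of the observed orbit is at least $q^{-\varepsilon'n}$ times its unconditional mass. Hence $H_{\tau+m}(s,j)\ge h_\tau(s+m,j,s-m)$, and submodularity gives (9).

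### B. Projection Inequalities

Fix $\tau$, an admissible pair $(s,j)$, and finitely many arguments of the profile. We drop $\tau$ from the notation. Let $\mathcal G$ be the set of pairs $(y,\phi)$ that have height $o(n)$ and realize these profile values, and $H(s,j)$, up to $o(n)$. By (3), $(\nu_N\times\sigma_\theta)(\mathcal G)\approx1$ for some $\theta$.

Draw $y\sim\nu_N$ and independent $\phi,\phi_1,\phi_2,\phi_3\sim\sigma_\theta$. By Jensen's inequality, all four pairs lie in $\mathcal G$ with probability $\approx1$. By Lemma 1(a), we may also require the six mutual distances of the four points to be $\approx1$.

By averaging, we fix $\phi_1,\phi_2,\phi_3\in\operatorname{supp}\sigma_\theta$ and one orbit of $K(sn,jn,sn)$. We identify this orbit with the group and give it the conditional measure. This yields a subset $A$ of the group, and subsets $A_\phi\subset A$ of measure $\approx1$ for a set of *good* points $\phi$ of $\sigma_\theta$-measure $\approx1$. The points of $A$ realize the profile for $\phi_1,\phi_2,\phi_3$, and those of $A_\phi$ do so for $\phi$ as well.

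If one of the subgroups under consideration has profile value $h'$, then each of its cosets through such a point has conditional measure $\approx q^{-(h'-H(s,j))n}$. The set in question therefore meets $\approx q^{(h'-H(s,j))n}$ cosets. For $m\le s/2$, we deduce
$$3h(s+m,\kappa s,s)\ge2H(s,\kappa s)+H(s+m,\kappa(s+m)),\tag{10}$$
$$2h(s+m,j,s)\ge H(s,j)+H(s+m,j)\quad\text{if }p=2,\ \tfrac{s+m}2\le j\le s,\tag{11}$$
$$3h(s+m,s+m,s)\ge H(s,s)+2H(s+m,s+m).\tag{12}$$

For (10), use Lemma 4(b). The values at $\phi_1,\phi_2,\phi_3$ determine $e_g$ up to $\approx1$ possibilities, because their Vandermonde determinant has valuation $o(n)$. In the situation of (11), the coefficient of $U$ vanishes, so two values suffice.

For (12), use Lemma 4(c) and the adjugate of the matrix with columns $(\phi_i,\phi_i^2,-1)^{\rm T}$. It has a kernel of size $\approx1$ and sends the three lines into the coordinate axes. Then apply the Loomis–Whitney inequality [20], which bounds the squared size of a subset of a triple product by the product of the sizes of its three two-coordinate projections.

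For odd $p$, write $H_\tau(s)=H_\tau(s,s)$. Then (9), (10), and (12) give
$$H_{\tau+m}(s)\ge\tfrac13\big(H_\tau(s-m)+H_\tau(s)+H_\tau(s+m)\big).\tag{13}$$
For $p=2$, $s/2<j<s$, and small $m$, (9) and (11) give
$$H_{\tau+m}(s,j)\ge\tfrac12\big(H_\tau(s-m,j)+H_\tau(s+m,j)\big).\tag{14}$$
Given $\tau<\tau'$, iterate either inequality $l$ times with $m=(\tau'-\tau)/l$. The resulting symmetric random walk in $s$ has variance at most $lm^2\to0$, so its maximal displacement tends to zero in probability. Since $H_\tau$ is nonnegative and continuous, **$H_\tau$ is non-decreasing in $\tau$**. For $p=2$, continuity extends this to all admissible pairs.

### C. Reduction to a Linear Profile

Suppose that Theorem 1 fails for some $\varepsilon$. For each $T$, there is then a sequence of $n$ as above with $\operatorname{ht}(y_0)=o(n)$ and failure events of probability $\approx1$.

By Lemma 3(a) and (8), we may remove the outcomes with large heights or large $J_N$. Pigeonholing finitely many values $J_N/n$ at a time and diagonalizing, we obtain a profile with $H_T(1,1)\le3-\varepsilon$. Lemma 3(b) gives $H_\tau(2\tau,2\tau)\ge\eta\tau$.

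Take a subsequential limit as $T\to\infty$, and then a subsequential limit of time shifts tending to infinity. By monotonicity, the resulting profile has a time-independent $H$ with
$$H(1,1)\le3-\varepsilon,\qquad H(s,s)\ge\eta s/2.\tag{15}$$
Writing $h=h_0$, inequality (9) becomes
$$h(s+m,j,s)+h(s,j,s-m)\le2H(s,j).\tag{16}$$
Moreover, $H$ is concave in $s$ by (13) or (14).

*Odd characteristic.* Put $3a=\lim_{s\to\infty}H(s)/s$. Concavity and (15) give $0<a<1$. Rescale by $\lambda\to\infty$ and pass to a limit, so that $H(s)=3as$. Then (12) and (16) give, for $m\le s/3$,
$$h(s+m,\kappa s,s)\le H(s,\kappa s)+am.\tag{17}$$

*Characteristic two.* In the open cone $s/2<j<s$, the right derivative $\partial_sH$ is non-increasing in $s$ by concavity, and in $j$ by submodularity. Any two coordinatewise ordered points of the cone are joined by a monotone staircase inside it. Hence $\partial_sH$ tends at infinity to its infimum, which we call $2a$.

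By (11), $h(s+m,s,s)\ge H(s,s)+am$. Combining this with (16) and (12) gives
$$H(s,s)-H(s-m,s-m)\ge3am.\tag{18}$$
Summing, we get $H(1,1)\ge3a$, so $a<1$.

Rescale by $\lambda\to\infty$ and pass to a limit. Then $H(s,j)=2as+B(j)$, and $B$ has slope at least $a$ by (18). Inequality (11) at the pair $(s-m,s/2)$ gives $h(s,s/2,s-m)\ge H(s,s/2)-am$, so (16) again yields (17). Finally, (10) and (17) imply $H(s,s/2)\le3as$. Since $H(2s,s)\ge H(s,s)\ge\eta s/2$, we have $a>0$.

In both cases we have thus found a profile satisfying (17) with $0<a<1$.

### D. Exclusion of Intermediate Slopes

Apply the construction of Subsection B to the pair $(3,3\kappa)$, and take the error polynomials modulo $t^n$. Fix a rational number $0<\delta<(1-a)/2$.

By (17), the sets $\mathcal X_i=\{e_g(\phi_i):g\in A\}$ have size $\lessapprox q^{an}$. So does $\{e_g(\phi):g\in A_\phi\}$ for good $\phi$. Define a further coordinate $Y$ and a number $a'$ as follows:

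- for odd $p$, let $Y=e_g(\phi_3)$ and $a'=a$;
- for $p=2$, let $Y$ be the coefficient of $U$ in $e_g$, and $a'=B(2)-B(3/2)$.

In both cases, $A_\phi$ yields $\approx q^{(2a+a')n}$ error polynomials, and the triple $(e_g(\phi_1),e_g(\phi_2),Y)$ determines $e_g$ up to $\approx1$ possibilities.

Let $\mathcal Y$ be the set of values of $Y$ on $A$. Each value has conditional measure $\gtrapprox q^{-a'n}$. Its class modulo $t^{\delta n}$ has conditional measure $\lessapprox q^{-a\delta n/2}$. This follows from (10) for odd $p$, and from Lemma 4(b) and the slope of $B$ for $p=2$. Therefore
$$|\mathcal Y|\lessapprox q^{a'n},\qquad\#\{(Y,Y')\in\mathcal Y^2:Y\equiv Y'\bmod t^{\delta n}\}\lessapprox q^{(2a'-a\delta/2)n}.\tag{19}$$

Let $\phi$ be good. By the Cauchy–Schwarz inequality, $\gtrapprox q^{(2a+2a')n}$ pairs $(e,e')$ of error polynomials from $A_\phi$ agree at both $\phi_2$ and $\phi$. Modulo $t^{n-o(n)}$, the difference of such a pair is a multiple of $(U-\phi_2)(U-\phi)$. Consequently, for some $n'=n-o(n)$,
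$$e'(\phi_1)\equiv e(\phi_1)+\lambda(\phi)(Y'-Y)\bmod t^{n'},\tag{20}$$
where
$$\lambda(\phi)=\begin{cases}\dfrac{(\phi_1-\phi_2)(\phi-\phi_1)}{(\phi_3-\phi_2)(\phi-\phi_3)}&\text{if }p\text{ is odd},\\[3mm]\dfrac{(\phi_1-\phi_2)(\phi-\phi_1)}{\phi-\phi_2}&\text{if }p=2.\end{cases}$$
In either case, $\lambda(\phi)=\lambda_0+\lambda_1/(\phi-\phi_*)$ with $\phi_*\in\{\phi_2,\phi_3\}$ and $|\lambda_1|\approx1$.

By (20), each pair is determined up to $\approx1$ possibilities by $(e(\phi_1),e(\phi_2),Y,Y')$. The pairs thus produce $\gtrapprox q^{(a+2a')n}$ triples $(e(\phi_1),Y,Y')$. By (19), the triples with $Y\equiv Y'\bmod t^{\delta n}$ are negligible.

Average over $\phi$ and fix the best remaining pair $(Y,Y')$. Choose a representative $\zeta\in O$ of $Y'-Y$, so that $|\zeta|\ge q^{-\delta n}$. Put $S=\mathcal X_1+t^{n'}O$, and let $\operatorname{vol}$ be the Haar measure with $\operatorname{vol}(O)=1$. Then
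$$\operatorname{vol}(S)\lessapprox q^{(a-1)n},\qquad\int\operatorname{vol}\big(S\cap(S-\lambda(\phi)\zeta)\big)\,d\sigma_\theta(\phi)\gtrapprox q^{(a-1)n}.\tag{21}$$

On the other hand, Plancherel's theorem and Lemma 1(b) bound this integral by
$$C\int_F|\widehat{\mathbf 1_S}(\xi)|^2\min\{1,|\lambda_1\zeta\xi|^{-\eta}\}\,d\xi\ \lessapprox\ q^{2\delta n}\operatorname{vol}(S)^2+q^{-\eta\delta n}\operatorname{vol}(S),$$
where we have split the range at $|\xi|=q^{2\delta n}$. Since $2\delta<1-a$, both terms are exponentially smaller than $q^{(a-1)n}$. This contradicts (21). ∎
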